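\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\cT{{\mathcal T}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\def\cW{{\mathcal W}}
\def\fh{{\mathfrak h}}
\def\fm{{\mathfrak m}}
\def\fr{{\mathfrak r}}
\def\wt{\widetilde}
\def\CM{\underline{\mathrm{CM}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ks}{ks}
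\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\inc}{in}

\title{Singularity category and classification of three-dimensional Gorenstein terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Donovan and Wemyss conjectured, and it is now a theorem, that the singularity under a smooth 3-fold flop is determined by its contraction algebra. For a 3-fold terminal singularity without a crepant resolution, the known general reconstruction theorems require a dg or $A_\infty$-structure. We prove that no higher structure is needed. Two complete Gorenstein terminal 3-fold singularities are isomorphic if and only if their singularity categories are equivalent as $\CC$-linear categories.
\end{abstract}

\section{Introduction}

In \cite{DW}, Donovan and Wemyss attached a finite dimensional algebra, the \emph{contraction algebra}, to a flopping contraction $Y\to\Spec R$ of a smooth 3-fold. Here $R$ is a complete Gorenstein terminal singularity or, equivalently \cite{Reid}, a complete isolated compound Du Val (cDV) singularity. The contraction algebra is the endomorphism algebra of a cluster tilting object in the singularity category $\mathrm D_{sg}(R)=\CM(R)$. They conjectured that it determines $R$.

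Hua \cite{Hua} obtained a version of the conjecture in which the algebra carries its $\ZZ/2$-graded $A_\infty$-structure, and asked whether that structure can be dropped. Two lines of work followed. With a higher structure, the result extends far beyond flops: Hua and Keller \cite{HK} showed that an isolated hypersurface singularity of given dimension is determined by its \emph{dg} singularity category, and Booth \cite{Booth} deduced a derived form of the conjecture for singular flops. Without a higher structure, the original conjecture was proved by Jasso, Keller and Muro \cite{JKM}, and again by Karmazyn, Lepri and Wemyss \cite{KLW}.

The second line of work needs a cluster tilting object, that is, a crepant resolution. Many cDV singularities have none. If $R$ is factorial, for instance, then $\Spec R$ is its own minimal model and the contraction algebra is zero. The dg theorem does not fill this gap, since a linear triangulated category can have inequivalent enhancements \cite{RVdB}. In this paper we remove the higher structure for all cDV singularities.

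\begin{theorem}\label{mainthm}
Let $R$ and $R'$ be complete isolated cDV singularities over $\CC$. Then $R\cong R'$ if and only if $\CM(R)$ and $\CM(R')$ are equivalent as $\CC$-linear categories.
\end{theorem}

The equivalence is not assumed to respect triangles or the shift. In particular, the triangulated singularity category is a complete invariant of Gorenstein terminal 3-fold singularities. When crepant resolutions exist, the theorem is a consequence of \cite{JKM}. Our proof uses neither that result nor the Mather--Yau theorem.

\begin{corollary}\label{global}
Let $Y$ and $Y'$ be complex quasi-projective 3-folds with Gorenstein terminal singularities. If $\mathrm D_{sg}(Y)$ and $\mathrm D_{sg}(Y')$ are equivalent as $\CC$-linear categories, then there is a bijection between the singular points of $Y$ and $Y'$ under which the completed local rings are isomorphic.
\end{corollary}

The proof is a Torelli argument. A general function $t\in R$ presents $R$ as a one-parameter smoothing of a Du Val singularity. After a base change $t=s^r$, the smoothing is described by an arc $\lambda$ in a Cartan subalgebra, its period vector. We show that the cocenter of $\CM(R)$ is the quotient of a lattice $L$ by the sublattice $H$ spanned by the gradients of the Weyl invariants at $\lambda$. The quotient map is given by the traces of the powers of $s$ on certain modules $N_\alpha$, pushed forward from the cover. A linear equivalence only knows the relation $s^r=t$ up to homotopy. The main step is to show that on the image of $N_\alpha$ this relation can be made exact, at the cost of an error killed by $t$. This recovers the root system and the lattice $H\cap tL$. Together with a bound on the error, these determine $\lambda$ up to changes that do not affect $R$.

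We use the computation of the cocenter of the deformed preprojective algebra by Karmazyn and Pan \cite{KP}, which extends work of Etingof, Latour and Rains \cite{ELR}. The description of Du Val deformations by periods and gradients of invariants is classical \cite{Looij,Slo,Saito}. In type $A$, Corollary \ref{center} concerns the quotient of a plane curve by its conductor, by a theorem of Esentepe \cite{Ese}.

Section \ref{sec:pre} recalls matrix factorizations and period vectors, and gives a criterion for two period vectors to define the same singularity. Section \ref{sec:trace} computes the cocenter. Section \ref{sec:root} constructs the modules $N_\alpha$ and studies their images under an equivalence. The main theorem is proved in Section \ref{sec:proof}.

\section{cDV singularities and their period vectors}\label{sec:pre}

\subsection{Matrix factorizations}

Put $S_0=\CC[[x,y,z]]$ and $S=S_0[[t]]$. Let $R=S/(W)$ be an isolated cDV singularity with maximal ideal $\fm$ and residue field $k$. We identify $\cT=\CM(R)$ with the homotopy category of matrix factorizations $(P,D)$ of $W$, and regard finitely generated $R$-modules as objects of $\cT$. We write $\Sigma$ for the shift and $\Hom^*$ for the $\ZZ/2$-graded morphisms. Every factorization is homotopy equivalent to a \emph{reduced} one, whose matrix has entries in the maximal ideal. A homotopy equivalence of reduced factorizations is an isomorphism.

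The category $\cT$ is Hom-finite and Krull--Schmidt. For an isolated singularity in $d$ variables, the Kapustin--Li trace
\[
\Tr(f)=\operatorname{Res}\left[\frac{\operatorname{str}(f\,\partial_1D\cdots\partial_dD)\,dx_1\cdots dx_d}{\partial_1W,\dots,\partial_dW}\right]
\]
defines a perfect pairing of parity $d$ on morphisms \cite{Murfet}. So the Serre functor of $\cT$ is the identity. The formula shows that $\Tr$ is additive for block triangular $D$ and $f$.

The algebra $\Hom^*(k,k)$ is the Clifford algebra of the quadratic part of $W$ \cite{Dyc}. Hence $k\cong\Sigma k$, and the indecomposable summands $G$ of $k$ are as follows.
\begin{equation}\label{corank}
\begin{array}{c|cccc}
\text{type of }R&\text{node}&\text{other }cA_1&cA_n,\ n\ge2&cD_n,\ cE_n\\ \hline
\text{number of isomorphism classes}&2&1&2&1\\
\dim\End(G)&1&2&2&8
\end{array}
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}
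\item[(1)] An object of $\cT$ is killed by $\fm$ if and only if it is a sum of summands of $k$.
\item[(2)] Let $F:\cT\to\cT'=\CM(R')$ be a linear equivalence. Then $R$ is the node if and only if $R'$ is. If neither is, $F$ takes two consecutive maps of a triangle to two consecutive maps of a triangle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\fm$ kills a reduced factorization $X$, then $X$ is a summand of its tensor product with the Koszul complex of $x,y,z,t$. That product is isomorphic to $X/\fm X$, a sum of copies of $k$. The converse is clear.

(2) Auslander--Reiten triangles have the form $\Sigma Z\to E\to Z$. We have $E=0$ exactly when the functor $\Hom(-,Z)$ is simple. Since $\Hom(k,Z)\ne0$, this forces $Z$ to be a summand of $k$ with $\End(Z)=\CC$. By \eqref{corank}, it occurs only for the node, where $\cT$ is semisimple.

In all other cases $\Sigma Z\to E$ is the minimal weak kernel of the minimal right almost split map to $Z$. Hence $F\Sigma Z\cong\Sigma FZ$. The cone of a map $f:X\to Y$ is the sum of its minimal weak cokernel and $\Sigma X_0$, where $X_0$ is a maximal summand of $X$ on which $f$ vanishes. Both parts are preserved by $F$.
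\end{proof}

\subsection{The period vector}\label{subsec:period}

Fix an ADE root system of rank $n$, with Cartan subalgebra $\fh$, Weyl group $\cW$, Coxeter number $h$ and exponents $1=m_1\le\dots\le m_n=h-1$. Identify $\fh$ with $\fh^*$ so that roots have square $2$. The Du Val equation $W_0$ has weight $h$ when $x,y,z$ have weights $h/2,\ h/2+1-w,\ w$, where:
\[
\begin{array}{c|ccccc}
&A_n&D_n&E_6&E_7&E_8\\ \hline
W_0-x^2&y^2+z^{n+1}&y^2z+z^{n-1}&y^3+z^4&y^3+yz^3&y^3+z^5\\
h&n+1&2n-2&12&18&30\\
w&1&2&3&4&6
\end{array}
\]
We have $m_2=w+1$ if $n\ge2$. In types $D$ and $E$ we have $h/2\ge2w-1\ge w+1$. We use the following two groups of standard facts.

\smallskip
\noindent\textbf{(F1)} (\cite{Slo,Saito}) The semiuniversal deformation of $W_0$ is $\mathbf W=W_0+\sum p_j\phi_j$ over $\fh/\cW$. Here $p_j$ is a basic invariant of degree $m_j+1$, and the $\phi_j$ are monomials $z^i$ or $yz^i$. Automorphisms of the root system lift to this family.

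The gradients $\theta_j=\nabla p_j$ are a basis of the equivariant polynomial vector fields over $\CC[\fh]^\cW$. Their determinant is a nonzero multiple of $\prod_{\beta>0}\beta$, and each root $\beta$ divides $(\beta,\theta_j)$. Their images on $\fh/\cW$ are a basis of the vector fields tangent to the discriminant. Thus, in $\CC[p,x,y,z]/(\mathbf W_x,\mathbf W_y,\mathbf W_z)$,
\begin{equation}\label{logfields}
\sum_l(\theta_j,\theta_l)\phi_l=\mathbf W\phi'_j,
\end{equation}
where the $\phi'_j$ form a basis over $\CC[p]$ and $\phi'_j$ has weight $m_j-1$. The matrix $\partial(\theta_j,\theta_l)/\partial p_n$ is invertible.

\smallskip
\noindent\textbf{(F2)} (\cite{CBH,CS,Kar}) Let $\mathbf\Lambda$ be the deformed preprojective algebra of the extended Dynkin quiver over $\CC[\fh]$. Its relation is $\sum[a,a^*]=\sum_{i=0}^n(\alpha_i,\lambda)e_i$, where $-\alpha_0$ is the highest root, and its arrows have weight $1/2$. Then $e_0\mathbf\Lambda e_0=\mathbf R:=\CC[\fh][x,y,z]/(\mathbf W)$. The modules $\mathbf M_i=e_i\mathbf\Lambda e_0$, $1\le i\le n$, are flat deformations of the McKay modules $M_i$. We have $\mathbf\Lambda=\End(\mathbf R\oplus\bigoplus\mathbf M_i)$, compatibly with base change, so the stable endomorphism algebra is $\mathbf A=\mathbf\Lambda/(e_0)$.

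The $\mathbf M_i$ come from the tautological bundles on a simultaneous resolution. Sending $\det\mathbf M_i$ to the fundamental weight $\omega_i$ identifies the class group of $\mathbf R$ with the weight lattice, $\cW$-equivariantly.

\smallskip
The fibre $\Pi$ of $\mathbf A$ at $0$ lies in weights at most $h/2-1$. Therefore
\begin{equation}\label{deep}
\text{functions of weight greater than $h/2-1$ act as zero on }\cT_0:=\CM(S_0/(W_0)).
\end{equation}

Call $t\in\fm$ \emph{general} if $R/(t)$ is Du Val with the least possible Milnor number. This is a nonempty Zariski open condition on a finite jet of $t$. Fix such a $t$ and put $O=\CC[[t]]$. By versality we may assume $W=W_0+\sum p_j(t)\phi_j$ with $p_j(t)\in tO$.

Let $\wt O=\CC[[s]]$ with $t=s^r$, where $r$ is even and sufficiently divisible. We normalize $\ord t=1$. The arc $p(t)$ lifts to a \emph{period vector}
\[
\lambda\in s\wt L,\qquad \wt L:=\fh[[s]].
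\]
No root vanishes on $\lambda$, since the singularity is isolated. For $\zeta=e^{2\pi i/r}$ we have $\lambda(\zeta s)=\sigma\lambda(s)$ with $\sigma\in\cW$. Define an action on $\wt L$ by $\gamma(f(s)\kappa)=f(\zeta s)\sigma^{-1}\kappa$. Let $L$ be the $O$-module of invariants, and let $\ell\mapsto\ell^\natural$ be the averaging map $\wt L\to L$. Put
\[
H=H(\lambda)=\bigoplus_jO\,\theta_j(\lambda)\subset L,\qquad \wt H=\wt O\cdot H.
\]
We often write $\theta_j$ for $\theta_j(\lambda)$. Note that $\theta_1$ is a multiple of $\lambda$.

\begin{lemma}\label{order}
An invariant polynomial of degree $d$ has order at least $d/w$ at $\lambda$. Hence $\ord\lambda\ge1/w$, and $\theta_j\in tL$ for $j\ge2$.
\end{lemma}

\begin{proof}
It suffices to show that $W$ has no terms of weight less than $h$ when $t$ has weight $w$. For general $a\in\CC$ the section $t=az$ is a deformation of $W_0$. By minimality of the Milnor number it has the same type.

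In type $A_n$, this says that $W-x^2-y^2$ has multiplicity $n+1$. In type $D_n$, write $W=x^2+zy^2+2p(t)y+f(z,t)$. Then $p\in t^2O$, and completing the square on the section shows that $zf-p^2$ has multiplicity $n$. So $zf$ and $p^2$ both have multiplicity at least $n$. In types $E_6,E_7,E_8$, write $W=x^2+y^3+yf(z,t)+g(z,t)$. The multiplicities of $(f,g)$ must be at least $(3,4)$, $(3,5)$, $(4,5)$ respectively. Each case gives the required bound.
\end{proof}

Let $T=S/(W,W_x,W_y,W_z)$, an Artinian complete intersection. By \eqref{logfields}, the Kodaira--Spencer map
\[
\ks:L\to T,\qquad \ell\mapsto\sum_l(\ell,\theta_l)\phi_l
\]
has kernel $H$. The ring $S/(W_x,W_y,W_z)$ is free over $O$, and $W$ is divisible by $t$ in it. So multiplication by $W/t$ identifies the Milnor algebra of $W_0$ with the annihilator of $t$ in $T$, and
\begin{equation}\label{torsion}
\ks(\theta_j/t)=(W/t)\,\phi'_j\qquad(j\ge2).
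\end{equation}
In particular, for $n\ge2$ the element $\ks(\theta_n/t)$ spans the socle of $T$.

\subsection{Changing the period vector}

Assume $n\ge2$. Any $\mu\in L$ with $\ord\mu\ge1/w$, on which no root vanishes, defines an isolated singularity $R_\mu$. Put $H^+(\mu)=H(\mu)+O\,\theta_n(\mu)/t$.

\begin{lemma}\label{trivial}
Let $\lambda_a=\lambda+a\eta$, where $\eta\in L$ and $\ord\eta\ge1/w$. Suppose that for $a$ in a Zariski open set $U\subset\CC$, the order of $\prod_\beta(\beta,\lambda_a)$ is finite and constant, and $\eta\in H^+(\lambda_a)$. Then the rings $R_{\lambda_a}$, $a\in U$, are isomorphic.
\end{lemma}

\begin{proof}
The algebras $T_a$ form a vector bundle on $U$, since they are presented by the matrix $((\theta_j,\theta_l))$, whose determinant has constant order. By hypothesis $\partial_aW=\ks(\eta)$ lies in the socle of each $T_a$. That socle is spanned by the Jacobian determinant of $(W,W_x,W_y,W_z)$, which in $T_a$ is $\pm W_t$ times the Hessian in $x,y,z$. Hence
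\[
\partial_aW\in(W,W_x,W_y,W_z,W_t)\subset\mathcal O(U)[[x,y,z,t]].
\]
So $\partial_a$ lifts to a derivation preserving $(W)$. This derivation preserves the ideal of the singular locus and therefore its radical $(x,y,z,t)$. Integrating it on finite jets along a path in $U$ gives the isomorphisms.
\end{proof}

We shall expand $\theta_j(\lambda+\eta)$ by Taylor's formula. By (F1), the derivatives satisfy
\begin{equation}\label{taylor}
d^l\theta_j(\theta_{j_1},\dots,\theta_{j_l})=\sum_ic_i\theta_i,\qquad
\deg c_i=m_j-m_i+\sum_{a=1}^l(m_{j_a}-1),
\end{equation}
with $c_i$ invariant. At $\lambda$, we have $c_i\in O$ and $\ord c_i\ge(\deg c_i)/w$.

\begin{prop}\label{moves}
\begin{enumerate}
\item[(1)] If $\eta\in H(\lambda)$, then $H(\lambda+\eta)\subset H(\lambda)$. If equality holds, then $R_{\lambda+\eta}\cong R_\lambda$.
\item[(2)] In types $D$ and $E$, we have $R_{\lambda+a\theta_n/t}\cong R_\lambda$ for all $a\in\CC$.
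\end{enumerate}
\end{prop}

\begin{proof}
(1) The inclusion follows from \eqref{taylor}. By taking determinants, $H(\lambda+a\eta)=H(\lambda)$ is an open condition on $a$, equivalent to the order of $\prod(\beta,\lambda+a\eta)$ being unchanged. Apply Lemma \ref{trivial}.

(2) Put $\lambda_a=\lambda+a\theta_n/t$. The polynomial $(\beta,\theta_n)/\beta$ has degree $h-2>w$, so $(\beta,\lambda_a)/(\beta,\lambda)$ is a unit. For $l\ge1$, the $l$-th Taylor term of $\theta_j(\lambda_a)$ is a combination of vectors $t^{-l}c_i\theta_i$ with
\[
\deg c_i\ge m_j-1+(l-1)(h-2).
\]
This bound is at least $lw$ for $j\ge2$, and it exceeds $lw$ for $j=n$. Hence $H^+(\lambda_a)\subset H^+(\lambda)$. The determinants have the same order, so equality holds. Apply Lemma \ref{trivial}.
\end{proof}

\section{The cocenter of the singularity category}\label{sec:trace}

\begin{definition}
The \emph{cocenter} $C(\cT)$ is the quotient of $\bigoplus_{X\in\cT}\End(X)$ by the relations $\tr(fg)=\tr(gf)$, and $\tr(1_Y)=\tr(1_X)+\tr(1_Z)$ for all triangles $X\to Y\to Z$. Here $\tr f$ denotes the class of $f$.
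\end{definition}

The cocenter is an $R$-module. Away from the node it is preserved by linear equivalences, by Lemma \ref{basic}.

Put $\wt R=R\otimes_O\wt O$ and $\wt\cT=\CM(\wt R)$. Let $\pi_*:\wt\cT\to\cT$ and $\pi^*$ be restriction and extension of scalars. Pulling (F2) back along $\lambda$ gives modules $\wt M_i$ and algebras $\Lambda$ and $A$. The ring $\wt R$ is an isolated singularity with a small resolution for each Weyl chamber. The algebra $\Lambda$ is a noncommutative crepant resolution \cite{VdB}, so $\wt M=\wt R\oplus\bigoplus\wt M_i$ is cluster tilting \cite{Iyama}. In particular the $\wt M_i$ generate $K_0(\wt\cT)$, and the determinant identifies $K_0(\wt\cT)$ with the weight lattice. We write $[X]\in\fh$ for the class of $X$.

Karmazyn and Pan \cite{KP} prove that $\omega_i\mapsto e_i$ identifies $\mathbf A/[\mathbf A,\mathbf A]$ with the module of polynomial vector fields on $\fh$ modulo the $\theta_j$. By base change,
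\begin{equation}\label{KP}
A/[A,A]\cong\wt L/\wt H.
\end{equation}

\begin{prop}\label{cocenter}
\begin{enumerate}
\item[(1)] We have $C(\wt\cT)\cong\wt L/\wt H$, with $\tr(f\cdot1_X)=f[X]$ for $f\in\wt O$. Nilpotent endomorphisms have trace in $s\wt L/\wt H$.
\item[(2)] There is a surjection $q:L\to C(\cT)$ with kernel $H$ such that $\pi_*(\ell)=q(\ell^\natural)$ for $\ell\in\wt L$.
\item[(3)] The injection $C(\cT)\cong L/H\to T$ given by $\ks$ is $R$-linear.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We show that the natural map $A/[A,A]\to C(\wt\cT)$ is bijective. Let $\tau$ be a linear form on $C(\wt\cT)$ which vanishes on $A$. It vanishes on all identities, since the $\wt M_i$ generate $K_0$. It descends to $\wt\cT/[\wt M]$, which is the abelian category of finite dimensional $A$-modules \cite{KR}. In that category $\tau(f)=\tau(f|_{\operatorname{im}f})$, so $\tau$ vanishes on nilpotent endomorphisms. Hence $\tau=0$, and the map is surjective.

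For a left inverse, send an endomorphism of a maximal Cohen--Macaulay module $X$ to its Hattori--Stallings trace on the $\Lambda$-module $\Hom_{\wt R}(\wt M,X)$, projected to $A/[A,A]$. This kills maps factoring through free modules. To check additivity, note that $\Hom_{\wt R}(\wt M,-)$ is exact up to modules of finite length. These have class zero in $K_0(\Lambda)$, since a simple module has a finite resolution by modules $Q/sQ$ with $Q$ projective.

Now use \eqref{KP}. Modulo $s$, the Hattori--Stallings trace is given by the alternating traces on the Tor groups with the simple modules. So it vanishes on nilpotent endomorphisms.

(2) On cocenters, $\pi_*\pi^*$ is multiplication by $r$. Thus $\pi_*$ is surjective and $\pi^*$ is injective. The module $\pi^*\pi_*X$ is filtered by the Galois conjugates of $X$. The trace constructed in (1) is additive along this filtration, because an endomorphism of a module of finite length can be triangularized. By the equivariance in (F2), it follows that $\pi^*\pi_*\ell=r\ell^\natural$. So we may take for $q$ the restriction of $\pi_*$ to $L$.

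(3) Here we work with the algebras of finite type over $\wt O$, before completion, which changes neither $A$ nor $T$. The standard length two bimodule resolution of $\Lambda$, followed by restriction to $e_0\Lambda e_0$, gives $\wt R$-linear maps
\[
\Lambda/[\Lambda,\Lambda]\cong HH^2_{\wt O}(\Lambda)\to HH^2_{\wt O}(\wt R).
\]
The matrix trace splits the inclusion $\wt Re_0\to\Lambda/[\Lambda,\Lambda]$. Its kernel is therefore isomorphic to $A/[A,A]$ as an $\wt R$-module. The element of this kernel corresponding to $\ell\in\wt L$ is $\sum_{i=0}^n(\alpha_i,\ell)e_i$, the Hochschild class of the deformation $\lambda+\epsilon\ell$. Its image in $HH^2_{\wt O}(\wt R)$ is the Kodaira--Spencer class of $\ell$, in the submodule $T\otimes_O\wt O$ of commutative deformations. So $\wt L/\wt H\to T\otimes_O\wt O$ is $\wt R$-linear. Now take invariants.
\end{proof}

\begin{corollary}\label{center}
Let $\bar R$ be the image of $R$ in the ring $Z(\cT)$ of endomorphisms of the identity functor. If $R$ is not the node, a linear equivalence $\cT\to\cT'$ maps $\bar R$ onto $\bar R'$.
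\end{corollary}

\begin{proof}
Since $T$ is Gorenstein, its submodule $C(\cT)$ has simple socle. So the dual $C(\cT)^*$ is generated over $R$ by one trace form $\tau$. The Kapustin--Li trace lies in $C(\cT)^*$ and is nondegenerate, so $\tau$ is nondegenerate too.

Suppose $c\in Z(\cT)$ and the form $f\mapsto\tau(cf)$ lies in $C(\cT)^*$. Then it equals $f\mapsto\tau(af)$ for some $a\in R$, and nondegeneracy gives $c=a$. Therefore
\[
\bar R=\{c\in Z(\cT):c\cdot C(\cT)^*\subset C(\cT)^*\}.
\]
This description is preserved by linear equivalences.
\end{proof}

\begin{corollary}\label{error}
Assume $R$ has type $D$ or $E$. If $f$ is an endomorphism in $\cT$ with $tf=0$, then $\tr f$ lies in the span of the $q(\theta_j/t)$ with $m_j\ge h/2$. If $\fm f=0$, then $\tr f\in\CC\,q(\theta_n/t)$.
\end{corollary}

\begin{proof}
The map $f$ factors through the cone of $t$, which comes from $\cT_0$. By \eqref{deep}, $\tr f$ is killed by $t$ and by all functions of weight greater than $h/2-1$. The Milnor algebra of $W_0$ is Gorenstein with socle of weight $h-2$. So the annihilator of these functions in it is the part of weight at least $h/2-1$. Both claims now follow from Proposition \ref{cocenter}(3) and \eqref{torsion}.
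\end{proof}

\section{Deformations of the residue field}\label{sec:root}

In this section $n\ge2$. Write $W=W_0+tQ$. Restriction of scalars $i_*:\cT_0\to\cT$ is given by
\begin{equation}\label{push}
i_*(P,D_0)=\left(P\oplus\Sigma P,\ \begin{pmatrix}D_0&t\\Q&-D_0\end{pmatrix}\right).
\end{equation}
Let $\rho$ send a morphism to its upper right block modulo $t$. There is an exact sequence
\begin{equation}\label{rho}
0\to\Hom^*(X,Y)\xrightarrow{i_*}\Hom^*(i_*X,i_*Y)\xrightarrow{\rho}\Hom^{*-1}(X,Y)\to0.
\end{equation}
Indeed, the connecting map is multiplication by $Q|_{t=0}$. Its terms have weight at least $h-w$ by Lemma \ref{order}, so it acts as zero by \eqref{deep}.

Let $M=M_i$, where $i$ is a vertex adjacent to the extending vertex. Put $\omega=\omega_i$, $\Omega=\cW\omega$ and $G=i_*M$. In type $A$, the two choices of $i$ give the two indecomposable summands of $k$.

In types $D$ and $E$, the set $\Omega$ is the root system, $M$ is the residue field in $\cT_0$, and $G=k$. The algebra $\Hom^*(M,M)$ is generated by anticommuting odd elements $\psi_x,\psi_y,\psi_z$ with $\psi_x^2=1$ and $\psi_y^2=\psi_z^2=0$. We give the differential weight $h/2$, so that these generators have weights $0$, $w-1$, $h/2-w$. Put $\xi=\psi_x\psi_y\psi_z$. The monomial basis has three layers:
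\[
\begin{array}{lll}
B_0=\{1,\psi_x\},&B_1=\{\psi_y,\psi_z,\psi_x\psi_y,\psi_x\psi_z\},&B_2=\{\psi_y\psi_z,\xi\},\\
\text{weight }0,&\text{weights in }[w-1,\,h/2-w],&\text{weight }h/2-1.
\end{array}
\]
The algebra $\Hom^*(G,G)$ has one more anticommuting generator $\psi_t$, with $\psi_t^2=0$ and $\rho(\psi_t)=1$.

We shall use the homological perturbation lemma in the following form. The morphism complex between two graded deformations of $M$ over a graded ring $B$ has a \emph{minimal model} $\Hom^*(M,M)\otimes B$. In its differential, the entry from a basis element $a$ to a basis element $b$ has degree
\begin{equation}\label{degree}
h/2+\operatorname{weight}(a)-\operatorname{weight}(b).
\end{equation}
The linear part of the differential is the graded commutator with the first order classes of the two deformations.

\subsection{The modules $N_\alpha$}

In types $D$ and $E$, the graded versal deformation of $M$, as a factorization of $W_0$, has one parameter $u$ of weight $1$, dual to $\xi$. The other parameters have weight at least $w$, and the obstructions have weight at least $h/2+1>w$. Killing all weights $\ge w$ gives a deformation $\cG$ of $M$ over $\CC[u]/(u^w)$ with first order class $\xi$. In type $A$, where $w=1$, put $\cG=M$.

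Modulo the $p_j$ and all forms of degree $\ge w$, the module $\mathbf M_i$ is induced from $\cG$ by a linear form $u$ on $\fh$. For $\alpha=\tau^{-1}\omega\in\Omega$, with $\tau\in\cW$, let $\wt M_\alpha$ be the pullback of $\mathbf M_i$ along $\tau\lambda$. Put $N_\alpha=\pi_*\wt M_\alpha$. Then $[\wt M_\alpha]=\alpha$, and Lemma \ref{order} gives
\begin{equation}\label{modt}
\wt M_\alpha/t\wt M_\alpha\cong\cG\otimes_{\CC[u]}\wt O/(t),\qquad u\mapsto u(\tau\lambda).
\end{equation}

\begin{lemma}\label{test}
\begin{enumerate}
\item[(1)] Let $X\in\wt\cT$ be a deformation of $M$, that is, $X/sX\cong M$. Then $[X]\in\Omega\cup\{0\}$.
\item[(2)] In types $D$ and $E$, we have $u(\tau\lambda)=c\,(\alpha,\lambda)$ for a constant $c\ne0$. Suppose $0<j<r$ and $X$ is a deformation of $M$ which is trivial modulo $s^j$, with class $a\xi$ in order $j$, where $a\in\CC$. Then $c\,([X],\lambda)\equiv as^j\pmod{s^{j+1}}$.
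\item[(3)] Multiplication by $t$ on $N_\alpha$ is nonzero in $\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the small resolution belonging to a chamber in which $[X]$ is dominant. Pull $X$ back to it and divide by torsion. The resulting sheaf is flat over $\wt O$. Its special fibre is an extension of the tautological bundle of $M$ by a sheaf supported on the exceptional curves. These curves have the negatives of the simple roots as their classes. So $[X]$ is a dominant weight less than or equal to the dominant element of $\Omega$. That element is minuscule or is the highest root, which proves the claim.

(2) Consider the minimal model of the endomorphism complex of $\mathbf M_i$ over $\CC[\fh]$. At a general point of the hyperplane $\omega^\perp$, the algebra $\mathbf A$ has a simple module whose dimension vector is the highest root $\omega$ \cite{CBH}. This module has dimension $2$ at $i$, so the even cohomology at that point has dimension at least $4$. The even and odd parts of the minimal model both have rank $4$. Therefore \emph{every entry of the differential is divisible by the linear form $\omega$}. The entry from $\psi_x$ to $\psi_y\psi_z$ is $\pm2u$. Hence $u=c\,\omega$ for some $c\in\CC$.

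For any $X=(P,D)\in\wt\cT$, the map $\partial_sD$ is closed modulo $s^{r-1}$. Put $b(X)=\Tr(\partial_sD)\in\wt O/(s^{r-1})$, using the trace for $W_0$ normalized by $\Tr\xi=1$. The function $b$ is additive on triangles. On $\cG$ we have $\Tr(\partial_uD)=1$ by homogeneity. Since $\Omega$ spans $\fh$, formula \eqref{modt} gives
\[
b(X)=c\,\partial_s([X],\lambda)
\]
for all $X$. This implies the congruence.

Suppose $c=0$. Apply the same argument, modulo $s$, to the arc $s\lambda_0$ with $\lambda_0$ strictly dominant. The first order class of each $\wt M_l$ then has trace zero. By its weight, this class lies in the line of $\Ext^1(M_l,M_l)$ dual to the scalars, so it is zero. Thus all $\wt M_l$ are trivial modulo $s^2$. The injection of $A/s^2A$ into the stable endomorphisms of $\bigoplus\wt M_l/s^2$ is then onto by Nakayama's lemma, so $A/s^2A$ is free over $\CC[s]/(s^2)$. Taking the trace of left multiplication by the preprojective relation gives $\sum_l(\alpha_l,\lambda_0)\dim e_l\Pi=0$. This is impossible.

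(3) Suppose $\eta$ is an $S$-linear null-homotopy of $t$ on $N_\alpha$. Then $\sum_{a=0}^{r-1}s^a\eta s^{r-1-a}$ commutes with $s$, so $s^{2r-1}$ kills $\wt M_\alpha$ in $\wt\cT$. It is therefore enough to show that any $f\in\wt O$ which kills $\wt M_\alpha$ has order at least $2$.

In type $A$, the stable endomorphism ring is the quotient of $\wt O$ by $\prod_{\beta\in\Omega\setminus\{\alpha\}}(\alpha-\beta,\lambda)$. This product has order at least $n\ge2$.

In types $D$ and $E$, write $f\cdot1$ as the boundary of an odd element $\nu$ of the minimal model. The $\psi_y\psi_z$-coordinate of this boundary vanishes. Dividing that equation by $(\alpha,\lambda)$, and using $c\ne0$ and \eqref{degree}, we see that the $\psi_x$-coordinate of $\nu$ has order at least $(w-1)/w$. The entry from $\psi_x$ to $1$ has degree $h/2$, and the other entries into $1$ have degree at least $h/2+w-1$. Hence $\ord f\ge(h/2+w-1)/w\ge2$.
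\end{proof}

For $1\le j\le w$, put $G_j=i_*(\cG/u^j)$. Let $\pr:G_j\to G$ be the projection and $\inc:G\to G_j$ multiplication by $u^{j-1}$.

\begin{lemma}\label{visible}
In types $D$ and $E$, let $f\in\End(G)$ satisfy $\inc\circ f\circ\pr=0$ on $G_j$. Then $f\in\rad^2\End(G)$.
\end{lemma}

\begin{proof}
We may assume $j\ge2$. We first show that an element $g\in\Hom^*(M,M)$ with $\inc\circ g\circ\pr=0$ in $\cT_0$ lies in the span of $B_2$.

The endomorphism complex of $\cG/u^j$ has minimal model $\Hom^*(M,M)\otimes B$ with $B=\CC[u_1,u_2]/(u_1^j,u_2^j)$. The map $\inc\circ g\circ\pr$ corresponds to $(u_1u_2)^{j-1}g$. In each parity, the differential is a $4\times4$ matrix whose entry from $B_0$ to $B_2$ is, up to sign, $e=u_1\pm u_2$. By \eqref{degree}, the other entries in the same row or column have degree at least $w$. All remaining entries have degree at least $2w-1$.

In $B$, forms of degree at least $w$ are divisible by $e$, and forms of degree at least $2w-1$ vanish. So the matrix is $e$ times the product of a column and a row. Here the column $\mathbf c$ has $B_2$-coordinate $1$, and its other coordinates have positive degree. If $(u_1u_2)^{j-1}g=b\,\mathbf c$, then the $B_2$-coordinate shows that $b$ lies in the socle of $B$. So the other coordinates of $b\,\mathbf c$ vanish, as required.

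Applying this to $\rho(f)$ gives $\rho(f)\in\CC\xi$. By \eqref{rho}, $f=i_*g+a\psi_t\xi$ with $a\in\CC$. Now $\xi\circ\pr=0$, because $\pr$ factors through $G_2$. Since $i_*$ is faithful, we get $\inc\circ g\circ\pr=0$, and so $g\in\CC\psi_y\psi_z$. Both terms of $f$ lie in $\rad^2\End(G)$.
\end{proof}

\subsection{Transport along a linear equivalence}

We need a way to pass from deformations of $G$ to deformations of $M=(P,D_0)$. Let $\cN$ be a factorization of $W$ which deforms \eqref{push} over $\CC[[u]]$ or a quotient of it. Its upper right block $\Theta$ satisfies $\Theta\equiv t\pmod u$. Put $\bar\cN=\operatorname{coker}\Theta$, with the differential induced by the upper left block. Then:
\begin{itemize}
\item $\bar\cN$ is free over $S_0[[u]]$, or its corresponding quotient, and reduces to $M$ modulo $u$. The element $t$ acts on it by a closed endomorphism.
\item The surjection $\cN\to\bar\cN$ has contractible kernel, namely the sum of the second summand and its image under the differential.
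\item If $\Theta\equiv t+u^jg\pmod{u^{j+1}}$, then $t$ acts on $\bar\cN/u^{j+1}$ as $-u^jg|_{t=0}$.
\item If $\Theta=t$, then $\bar\cN$ is a factorization of $W_0$ and $\cN\cong i_*\bar\cN$.
\end{itemize}

For the rest of this section we fix a linear equivalence $F:\cT\to\cT'$ with the following properties, which will be arranged in Section \ref{sec:proof}. The rings $R,R'$ are either both of type $A$ or both of type $D$ or $E$. The functor $F$ takes multiplication by $t$ to multiplication by a general element of $R'$, also called $t$. Finally $FG=G'=i_*M'$. We use the same $r$ on both sides, and primes mark the objects attached to $R'$.

\begin{lemma}\label{transport}
There is a deformation $\cG'$ of $M'$ over $\CC[u]/(u^w)$, as a factorization of $W'_0$, such that the functors $Fi_*(\cG\otimes-)$ and $i_*(\cG'\otimes-)$ on finite dimensional $\CC[u]/(u^w)$-modules are isomorphic. In types $D$ and $E$, the first order class of $\cG'$ is a nonzero multiple of $\xi$.
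\end{lemma}

\begin{proof}
In type $A$ there is nothing to prove, so assume type $D$ or $E$.

\emph{Step 1: a deformation of $G'$.} The category of $\CC[u]/(u^w)$-modules is generated by the standard injections and surjections between the $\CC[u]/(u^j)$. They induce maps $a_j:G_j\to G_{j+1}$ and $b_j:G_{j+1}\to G_j$. We construct inductively deformations $\cN_j$ of $G'$ over $\CC[u]/(u^j)$, with isomorphisms $\cN_j\cong FG_j$ compatible with these maps.

Given $\cN_j$, Lemma \ref{basic} lets us represent $Fb_j$ by a surjection of factorizations $b:Y\to\cN_j$ with kernel $G'$, whose inclusion represents $F(\inc)$. Since $b$ is split as a map of modules, we can represent $Fa_j$ by a chain map $a$ with $ba=u$ exactly. Let $u$ act on $Y$ by $ab$. Then $a$ and $b$ are $u$-linear, and $u^{j+1}=0$ on $Y$.

The map $a$ sends $u^{j-1}\cN_j\cong G'$ to $\ker b=G'$ by an endomorphism $e$ with $F(\inc)(e-1)=0$. By Lemma \ref{visible} we have $\inc\ne0$. Since $\End(G')$ is local, $e$ is invertible. It follows that $Y$ is free over $S[u]/(u^{j+1})$, and we take $\cN_{j+1}=Y$.

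\emph{Step 2: the first order class.} Put $\cN=\cN_w$, with first order class $\xi'$. Let $\fr=(\psi_y,\psi_z,\psi_t)$ be the radical of $\Hom^*(G',G')$. The kernel of $-\circ\pr:\End(G)\to\Hom(G_2,G)$ consists of the multiples of $\xi$ by odd elements. So it lies in $\rad^2$ and not in $\rad^3$. The same then holds in $\cT'$, which gives $\xi'\in\fr^2\setminus\fr^3$.

\emph{Step 3: making $\Theta=t$.} Suppose $\Theta\equiv t+u^jg\pmod{u^{j+1}}$ with $1\le j<w$, and put $g_0=g|_{t=0}$. Then $t$ acts on $\cN_{j+1}$ as $-\inc\circ i_*g_0\circ\pr$. But $t$ kills $\cN_{j+1}\cong FG_{j+1}$. Lemma \ref{visible}, transported by $F$, shows that the class of $g_0$ lies in $\CC\psi_y\psi_z$.

For $j=1$ this class is $\rho(\xi')$. Together with Step 2, this gives $\xi'=c_0\xi+c_0'\psi_y\psi_z\psi_t$ with $c_0\ne0$. Consequently
\[
[\psi_x\psi_t,\xi']=-2c_0\,\psi_y\psi_z\psi_t.
\]
For any $j$, conjugate the differential by $1+u^{j-1}\delta$, where $\delta$ is a closed representative of a multiple of $\psi_x\psi_t$. The terms of order less than $j$ do not change. The coefficient of $u^j$ changes by a cocycle of class $[\delta,\xi']$; when $j=1$ this uses $\fr^4=0$. So we can choose $\delta$ to make $g_0$ null-homotopic.

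Conjugating by a matrix $1+u^j\left(\begin{smallmatrix}0&\eta\\0&0\end{smallmatrix}\right)$ now makes $g_0=0$. Then $g$ is divisible by $t$, and a block diagonal conjugation congruent to $1$ modulo $u^j$ removes it. By induction we reach $\Theta=t$, and we take $\cG'=\bar\cN$. Its first order class is $c_0\xi$.
\end{proof}

The next proposition corrects the endomorphism $F(s)$ of $FN_\alpha$ to an exact $r$-th root of $t$.

\begin{prop}\label{root}
For each $\alpha\in\Omega$ there are a deformation $X_\alpha\in\wt\cT'$ of $M'$, a unipotent automorphism $v$ of $X_\alpha$, and an isomorphism $FN_\alpha\cong\pi_*X_\alpha$ under which
\[
F(s)=sv\qquad\text{and}\qquad t(v-1)=0\quad\text{in }\cT'.
\]
In types $D$ and $E$ there is also a constant $c_1\ne0$, independent of $\alpha$, with the following property. If $0<j<r$ and $(\alpha,\lambda)\equiv as^j\pmod{s^{j+1}}$, then $X_\alpha$ is trivial modulo $s^j$ and
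\begin{equation}\label{leading}
([X_\alpha],\lambda')\equiv c_1as^j\pmod{s^{j+1}}.
\end{equation}
\end{prop}

\begin{proof}
Represent $N'=FN_\alpha$ by a reduced factorization, and $F(s)$ by a chain map $\varsigma$. Since $F(s)$ is nilpotent, $\varsigma$ is topologically nilpotent. Let $\cN$ be a reduced model, over $S[[s]]$, of the cone of $s-\varsigma$ on $N'[[s]]$. Over $S$ it is homotopy equivalent to $N'$, with $s$ acting as $F(s)$. Its special fibre is the cone of $F(s)$, which is $G'$ by Lemma \ref{basic}.

By \eqref{modt} and Lemma \ref{transport}, the quotient map $N_\alpha\to N_\alpha/tN_\alpha$ gives a map
\[
N'\to K:=i_*\bigl(\cG'\otimes_{\CC[u]}\CC[s]/(s^r)\bigr)
\]
which commutes with $s$ up to homotopy. A choice of homotopy gives an $s$-linear map $\cN/s^r\to K$. Modulo $s$, this is an endomorphism of $G'$ which fixes the nonzero map $N'\to G'$. Hence it is invertible, and $\cN/s^r\cong K$.

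We may therefore assume $\Theta\equiv t\pmod{s^r}$. On $\bar\cN$ we then have $t=s^rv_0$ for a closed $S[[s]]$-linear endomorphism $v_0$. It lifts to $\cN$, because the kernel of $\cN\to\bar\cN$ is contractible. Since $F(s)^r=t$, we obtain $t(1-v_0)=0$ on $N'$.

By Lemma \ref{test}(3), $1-v_0$ is not invertible. As $M'$ is reduced and indecomposable, $1-v_0$ is topologically nilpotent. So we can form $\tilde s=sv_0^{1/r}$ by the binomial series, and $\tilde s^r=t$ holds exactly on $\bar\cN$. The module $\bar\cN$ is free over $S_0[[\tilde s]]$ with special fibre $M'$. It defines $X_\alpha\in\wt\cT'$ with $\pi_*X_\alpha\cong N'$. Put $v=v_0^{-1/r}$ and rename $\tilde s$ as $s$.

For the last assertion, recall that modulo $t$, and in the old parameter, $\bar\cN$ is induced from $\cG'$ by $u\mapsto c(\alpha,\lambda)$. So it is trivial modulo $s^j$, with class $c_0ca\,\xi$ in order $j$. Changing the parameter preserves triviality. It multiplies the class by a unipotent automorphism of $M'$, and such automorphisms fix $\xi$. Now apply Lemma \ref{test}(2) to $R'$.
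\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[\bf Proof of Theorem \ref{mainthm}]
An isomorphism of rings gives an equivalence. Conversely, let $F:\cT\to\cT'$ be a linear equivalence.

\smallskip
\emph{Step 1: reductions.} By Lemma \ref{basic} we may assume that neither ring is the node. Corollary \ref{center} gives $\bar R\cong\bar R'$. By Lemma \ref{basic}(1), $F$ matches the summands of the two residue fields. So $R$ and $R'$ lie in the same column of \eqref{corank}.

In the second column they are simple singularities of type $A_l$. The category of $A_{2l}$ has $l$ indecomposables, all fixed by $\Sigma$. The category of $A_{2l-1}$ has $l+1$, two of which are exchanged \cite{Yoshino}. Hence $R\cong R'$ in this case.

In the remaining cases, consider the vector space of pairs in $\fm\times\fm'$ with the same image in $\bar R\cong\bar R'$. It surjects onto both factors, so it contains a pair of general elements. We call both of them $t$. Choose $M'$ with $FG\cong i_*M'$. Proposition \ref{root} now applies. Put $\alpha'=[X_\alpha]\in\Omega'\cup\{0\}$. The same constructions apply to $F^{-1}$.

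We identify $C(\cT)$ with $C(\cT')$ by $F$. By Propositions \ref{cocenter} and \ref{root}, for $f\in\wt O$ we have
\begin{equation}\label{compare}
q((f\alpha)^\natural)=\tr\bigl(f(sv)\mid\pi_*X_\alpha\bigr),\qquad
q'((f\alpha')^\natural)=\tr\bigl(f(s)\mid\pi_*X_\alpha\bigr).
\end{equation}

\smallskip
\emph{Step 2: the root system.} Put $V^j=q(L\cap s^j\wt L)$, and define $V'^j$ in the same way. Since $v$ is unipotent, Proposition \ref{cocenter}(1) and \eqref{compare} give
\[
q((s^j\alpha)^\natural)\equiv q'((s^j\alpha')^\natural)\pmod{V'^{j+1}}.
\]
Thus $V^j\subset V'^j$, and equality holds by symmetry.

Let $\lambda_0\in\fh$ be the leading coefficient of $\lambda$ if $\ord\lambda<1$, and let $\lambda_0=0$ otherwise. By Lemma \ref{order}, $H\subset O\lambda+tL$. Decomposing $\fh$ into eigenspaces of $\sigma$, we obtain
\[
\bigoplus_{0\le j<r}V^j/V^{j+1}\cong\fh/\CC\lambda_0.
\]
So there is an isomorphism $\fh/\CC\lambda_0\to\fh'/\CC\lambda'_0$ which intertwines $\sigma$ and $\sigma'$ and sends the class of $\alpha$ to that of $\alpha'$.

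In type $A$, both $\lambda_0$ and $\lambda'_0$ vanish. In the other types, \eqref{leading} for $F$ and $F^{-1}$ shows that either both vanish, or
\[
\ord\lambda=\ord\lambda'<1\qquad\text{and}\qquad(\alpha',\lambda'_0)=c_1(\alpha,\lambda_0)\quad\text{for all }\alpha\in\Omega.
\]
In the latter case $\lambda_0$ and $\lambda'_0$ have the same monodromy eigenvalue.

The map $\kappa\mapsto(\kappa\bmod\CC\lambda_0,\ (\kappa,\lambda_0))$ is injective on the real span of the roots, because the form is definite there. The same holds for $R'$. It follows that $\alpha\mapsto\alpha'$ extends to a linear isomorphism $\fh\to\fh'$ intertwining $\sigma$ and $\sigma'$. In particular $\alpha'\ne0$, so $\Omega$ injects into $\Omega'$. By symmetry this injection is a bijection.

The roots are the elements of $\Omega$ in types $D$ and $E$, and their nonzero differences in type $A$. So we have an isomorphism of root systems. Using it and (F1), we may assume
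\[
\fh'=\fh,\qquad L'=L,\qquad\alpha'=\alpha,\qquad R=R_\lambda,\qquad R'=R_{\lambda'}.
\]

\smallskip
\emph{Step 3: the lattices.} The endomorphism $f(sv)-f(s)$ is a multiple of $v-1$, so it is killed by $t$ in $\cT'$. By \eqref{compare}, every value of $q-q'$ is a sum of traces of endomorphisms killed by $t$. Thus $q=q'$ on $tL$, and
\begin{equation}\label{lattice}
H(\lambda)\cap tL=H(\lambda')\cap tL.
\end{equation}
If $\ord\lambda\ge1$, this says $H(\lambda)=H(\lambda')$, and Proposition \ref{moves}(1) finishes the proof.

We now assume $\ord\lambda=\ord\lambda'<1$, so that the type is $D$ or $E$. The lattice \eqref{lattice} is then
\[
H^-=O\,t\lambda\oplus\bigoplus_{j\ge2}O\,\theta_j(\lambda)=O\,t\lambda'\oplus\bigoplus_{j\ge2}O\,\theta_j(\lambda').
\]

\smallskip
\emph{Step 4: the error term.} Put $J=\{n\}$ in type $D$, and $J=\{j:m_j\ge h/2\}$ in type $E$. We claim that $q(\lambda')=(q-q')(\lambda')$ lies in the span of the $q(\theta_j/t)$ with $j\in J$. In type $E$ this is Corollary \ref{error}.

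In type $D$, write $\lambda'=\sum f_\alpha\alpha$, where $f_\alpha$ is a constant multiple of $(\alpha,\lambda')$. Since $w=2$, each $f_\alpha$ is divisible by $s^{r/2}$, and $X_\alpha$ is trivial modulo $s^{r/2}$. As $\fm'$ kills $M'$, every element of $\fm'$ acts on $X_\alpha$ as $s^{r/2}$ times an endomorphism. Hence $\fm'$ multiplies $f_\alpha(sv)-f_\alpha(s)$ into multiples of $t(v-1)=0$. The claim follows from the second part of Corollary \ref{error}.

We can therefore write
\[
\lambda'=e\lambda+\theta^++\eta,\qquad e\in O,\quad\theta^+\in H^-,\quad\eta=t^{-1}\sum_{j\in J}a_j\theta_j(\lambda),\quad a_j\in\CC.
\]
For $j\in J$ we have $m_j-1>w$, so both $\theta^+$ and $\eta$ have order greater than $\ord\lambda$. Thus $e$ is a unit.

We have $H(e\lambda)=H(\lambda)$, so by Proposition \ref{moves}(1) we may assume $e=1$. Next, $(\beta,\theta^+)/(\beta,\lambda')$ has positive order for every root $\beta$, by the second description of $H^-$. Comparing determinants gives $H(\lambda'-\theta^+)=H(\lambda')$. By Proposition \ref{moves}(1) again, we may assume $\lambda'=\lambda+\eta$. These changes preserve \eqref{lattice}.

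\smallskip
\emph{Step 5: conclusion.} By Proposition \ref{moves}(2), it remains to show that $\eta\in\CC\theta_n/t$. In type $D$ this holds by the definition of $J$.

In type $E$, formula \eqref{lattice} gives $\theta_i(\lambda+\eta)\in H$ for all $i\ge2$. Consider the Taylor term of order $l\ge2$. By \eqref{taylor}, it is $t^{-l}$ times a combination of the $\theta_j$ whose coefficients are invariants of degree at least
\[
(w+1)-(h-1)+l(h/2-1)=w+(l-2)(h/2-1).
\]
Such an invariant has degree greater than $(l-1)w$, and hence order at least $l$, unless $l=2$ and its degree is exactly $w$. In type $E$ no basic invariant has degree $w$. So in that case the invariant is a sum of products of basic ones, and again has order at least $2$. Thus all these Taylor terms lie in $H$, and the linear term gives
\begin{equation}\label{linear}
\sum_{j\in J}a_j\,d\theta_i(\theta_j)\in tH\qquad(i\ge2).
\end{equation}

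Suppose the least $j$ with $a_j\ne0$ satisfies $j<n$. Take $i=n+1-j\ge2$, so that $m_i+m_j=h$. The exponents are distinct in type $E$. So for $j'>j$, the coefficient of $\theta_n$ in $d\theta_i(\theta_{j'})$ has positive degree and lies in $tO$.

Write $d\theta_i(\theta_j)=\sum_lg_l\theta_l$ on $\fh$. Here $g_n$ is a constant. Pairing with the Euler field gives
\[
m_i(\theta_i,\theta_j)=\sum_l(m_l+1)g_lp_l.
\]
Hence $hg_n=m_i\,\partial(\theta_i,\theta_j)/\partial p_n$. This is nonzero, because the last matrix in (F1) is invertible and, by degrees, antitriangular. So the coefficient of $\theta_n$ in \eqref{linear} is a unit, a contradiction. Therefore $\eta\in\CC\theta_n/t$, and $R\cong R'$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{global}]
The idempotent completion of $\mathrm D_{sg}(Y)$ is the product of the categories $\CM(\hat{\mathcal O}_{Y,p})$ over the singular points \cite{Orlov}. A node contributes two copies of the category of finite dimensional vector spaces. Any other point contributes one block, which is not semisimple. Indeed, every nonzero object receives a nonzero map from $G$ or $\Sigma G$, and $\Hom(G,\Sigma G)\ne0$. A linear equivalence matches the blocks, so Theorem \ref{mainthm} applies.
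\end{proof}

\begin{remark}
It follows that two isolated cDV singularities with linearly equivalent singularity categories have quasi-equivalent dg singularity categories. We do not claim that the given equivalence lifts to the dg level, or that it is induced by an isomorphism of rings.
\end{remark}

\end{document}
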